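# Approximate equilibria are abundant: a polynomial-time approximation scheme for many-player games

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every game with $n$ players, $m$ actions each and payoffs in $[0,1]$, a uniformly random mixed profile is an $\varepsilon$-Nash equilibrium with probability at least $(\varepsilon/(1+\varepsilon))^{n(m-1)}$. This is nearly sharp. It gives a zero-error randomized polynomial-time approximation scheme for normal-form games with any number of players and boundedly many actions. For input size $N$, the best previous running time was $N^{O(\log\log\log N)}$ at fixed $\varepsilon$. We obtain $N^{O(1+\log\log(1/\varepsilon))}$. The method extends to games with many actions, to robust games, and to limited-perception games. We also show that grid search cannot be polynomial: two-action games need grid size $\Theta(\sqrt{\log n})$, which answers a question of Arieli and Babichenko.

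## 1. Introduction

Jia and Rinard [JR] study players who perceive a game imperfectly and maximize their worst-case payoffs. They ask whether equilibria exist, have short descriptions, and can be computed. Their short descriptions cover two players, and their efficient algorithms cover special zero-sum games. Their model contains every normal-form game, so an efficient algorithm for many players must first answer a classical question:

> If each player has boundedly many actions, can an $\varepsilon$-Nash equilibrium be found in time polynomial in the size of the payoff table?

We answer this question positively, using randomization, and then return to limited perception.

**Notation.** There are $n\ge2$ players with $m\ge2$ actions each and payoffs $u_i:[m]^n\to[0,1]$. Let $\Delta$ be the simplex on $[m]$, and put
$$X=\Delta^n,\qquad d=n(m-1),\qquad N=nm^n.$$
For $x\in X$, let $u_{ia}(x)$ be the expected payoff of player $i$ from action $a$. Thus $u_i(x)=\sum_a x_{ia}u_{ia}(x)$.

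A profile $x$ is an *$\varepsilon$-equilibrium* if $u_{ia}(x)\le u_i(x)+\varepsilon$ for all $i,a$. It is *$\varepsilon$-well-supported* if every action used with positive probability is within $\varepsilon$ of a best response, which is a stronger condition. It is *$k$-uniform* if all its probabilities are multiples of $1/k$.

Throughout, $0<\varepsilon\le1/2$, logarithms written $\log$ are binary, and $B$ is the bit length of the game and of $\varepsilon$. All our algorithms are Las Vegas: the output is always correct, and we bound the expected time.

### Previous results

Extending Lipton, Markakis and Mehta [LMM], Babichenko, Barman and Peretz [BBP] proved that $k$-uniform $\varepsilon$-equilibria exist with $k=O(\varepsilon^{-2}\log(nm/\varepsilon))$. Exhaustive search then takes time $N^{O(k)}$ in general, and $N^{O(\log\log\log N)}$ for fixed $m$ and $\varepsilon$. To my knowledge these were the best bounds at constant accuracy, even for $m=2$. For very small $\varepsilon$, real algebraic geometry gives time $(nm)^{O(nm)}\mathrm{poly}(B)$ [LM].

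Arieli and Babichenko [ArB] obtained polynomial time for fixed $m$ when a constant fraction of the players may have arbitrary regret. They left open whether a constant $k$ suffices to satisfy all the players.

For unbounded $m$, known polynomial-time algorithms guarantee only regret $1-O(1/n)$ [TDF]. Under the exponential time hypothesis for PPAD, no deterministic polynomial-time algorithm achieves any constant regret below $1$ [Ru, DLWZ].

### New results

**Theorem 1 (abundance).** In every game, a uniformly random point of $X$ is an $\varepsilon$-equilibrium with probability at least
$$\Big(\frac{\varepsilon}{1+\varepsilon}\Big)^{n(m-1)}.$$

If each player earns $1$ for action $1$ and $0$ otherwise, this probability equals $\varepsilon^{n(m-1)}$. So the bound is nearly sharp. It shows that guessing and checking is already polynomial for fixed $m$ and $\varepsilon$. The next theorem improves the exponent's dependence on $\varepsilon$ exponentially.

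**Theorem 2 (approximation scheme).** An $\varepsilon$-equilibrium can be found in expected time $(m\log(1/\varepsilon))^{O(nm)}\,\mathrm{poly}(B)$. For fixed $m$ this is
$$N^{O(1+\log\log(1/\varepsilon))}\,\mathrm{poly}(B).$$

For two actions and small constant $\varepsilon$, randomized algorithms need $2^{\Omega(n)}$ payoff queries [Ru]. The complexity of that case is therefore $2^{\Theta(n)}$.

**Theorem 3 (any number of actions).** Put $\Lambda=\varepsilon^{-2}\log^4(m/\varepsilon)$. Every game has an $\varepsilon$-well-supported equilibrium with average support size $O(\Lambda)$. One can be found in expected time $N^{O(\Lambda)}\mathrm{poly}(B)$.

Unlike the exponent in [BBP], $\Lambda$ does not depend on $n$.

**Theorem 4 (limited perception).** Suppose worst-case payoffs are given by an oracle, as defined in Section 6.

1. In a robust game [AgB], and hence in a limited-perception game with one capability level, an $\varepsilon$-equilibrium can be found in expected time $(m/\varepsilon)^{O(nm)}$.
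2. In a two-action limited-perception game with $L$ capability levels and $T$ listed possible perceptions, an $\varepsilon$-equilibrium can be found in expected time $N^{O(L\log(1/\varepsilon))}\mathrm{poly}(T)$.

**Theorem 5 (grids).** Fix $\varepsilon<1/2$. There are constants $c,C>0$ such that the following hold for all large $n$.

1. Some $n$-player two-action game has no $k$-uniform $\varepsilon$-equilibrium for any $k\le c\sqrt{\log n}$.
2. Every $n$-player two-action game has a $k$-uniform $\varepsilon$-equilibrium for every $k\ge C\sqrt{\log n}$.

The range of $\varepsilon$ is optimal, because uniform play is a $1/2$-equilibrium.

**The idea.** Earlier proofs round an exact equilibrium, and a union bound over the players costs a factor $\log n$. We instead use Brouwer's theorem to map the set of approximate equilibria *onto* a set of large volume. A bounded payoff function has bounded variance, so the rows of the Jacobian have bounded Euclidean length however many players there are. The map therefore expands volume by at most a constant factor per dimension.

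## 2. Tools

Norms of vectors are Euclidean, and $\|\cdot\|_F$ is the Frobenius norm. For a table $F:[m]^n\to\mathbb R$, write $F(x)$ for its expectation under $x$. This is a polynomial on the affine hull of $X$.

**Volume.** For a Lipschitz map $h:\mathbb R^q\to\mathbb R^q$ and a Borel set $E$, the area formula [EG] states that
$$\int_E|\det Dh|=\int\#\big(E\cap h^{-1}(w)\big)\,dw\ \ge\ \operatorname{vol}h(E).\tag{1}$$
The AM–GM inequality for singular values gives
$$|\det M|\le(\|M\|_F^2/q)^{q/2}\tag{2}$$
for every $q\times q$ matrix. Hence, if each coordinate of $h$ is $K$-Lipschitz,
$$\operatorname{vol}h(E)\le K^q\operatorname{vol}E.\tag{3}$$

**Hoeffding decomposition** [O, Chapter 8]. Fix $x\in X$ with positive entries. Every table is uniquely $F=\sum_{S\subseteq[n]}F_S$, where $F_S$ depends only on the actions of the players in $S$ and has mean zero in each of those actions. The terms are orthogonal in $L^2(x)$, so
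$$\sum_{S\ne\emptyset}\|F_S\|^2=\operatorname{Var}F.$$

**A dimension-free Lipschitz bound.** If $F$ takes values in $[0,1]$, then
$$|F(x)-F(x')|\le\|\sqrt x-\sqrt{x'}\|\qquad(x,x'\in X),\tag{4}$$
where square roots are taken entrywise. To see this, let $P,P'$ be the two product distributions and let $\beta_i=\langle\sqrt{x_i},\sqrt{x_i'}\rangle$. By Cauchy–Schwarz, their squared total variation distance is at most
$$\|\sqrt P-\sqrt{P'}\|^2=2\Big(1-\prod_i\beta_i\Big)\le2\sum_i(1-\beta_i)=\|\sqrt x-\sqrt{x'}\|^2.$$

In the algorithms it suffices to output an $O(\varepsilon)$-equilibrium and then rescale $\varepsilon$.

## 3. Proof of Theorem 1

Define
$$r_{ia}(x)=\varepsilon+\sum_b x_{ib}u_{ib}(x)-u_{ia}(x),\qquad g_{ia}(x)=\frac{x_{ia}\,r_{ia}(x)}{\varepsilon}.\tag{5}$$
Since $\sum_a g_{ia}(x)=1$, the polynomial map $g$ sends the affine hull of $X$ to itself. A profile $x\in X$ is an $\varepsilon$-equilibrium exactly when all $r_{ia}(x)\ge0$, and in that case $g(x)\in X$.

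The equation $g(x)=y$ describes the equilibria of a logarithmically perturbed game. Parametrizing equilibria by perturbations goes back to Harsanyi [H] and Kohlberg and Mertens [KM].

**Lemma 6.** If $y\in X$ has positive entries, then $y=g(x)$ for some $\varepsilon$-equilibrium $x$ with $x_{ia}\ge\varepsilon y_{ia}/(1+\varepsilon)$ for all $i,a$.

*Proof.* The continuous map
$$x\longmapsto\Big(\frac{\varepsilon y_{ia}+x_{ia}u_{ia}(x)}{\varepsilon+u_i(x)}\Big)_{i,a}$$
sends $X$ to itself, so it has a fixed point $x$. The lower bound on $x_{ia}$ is immediate. The fixed-point equation says $x_{ia}r_{ia}(x)=\varepsilon y_{ia}>0$. Hence $g(x)=y$ and all $r_{ia}(x)>0$. ∎

**Lemma 7.** At every $\varepsilon$-equilibrium $x$ with positive entries, $|\det Dg(x)|\le(1+1/\varepsilon)^d$.

*Proof.* The derivative is an endomorphism of the tangent space of $X$, so we may compute its determinant in any basis. Write tangent vectors as $\xi_{ia}=x_{ia}h_i(a)$. Here $h_i$ lies in the space $H_i$ of mean-zero functions in $L^2(x_i)$, which has dimension $m-1$. Use an orthonormal basis of each $H_i$.

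Let $A$ be a random action profile with law $x$. In these coordinates, the $i$-th component of $\varepsilon\,Dg(x)\xi$ is the function
$$a\longmapsto r_{ia}h_i(a)+Du_i(x)\xi-\sum_{j\ne i}\mathbb E\big[u_i(A)h_j(A_j)\mid A_i=a\big].$$
This function has mean zero, so we may subtract from each term its mean. The middle term is constant in $a$ and disappears. Put $v=u_i(x)$. The blocks of $\varepsilon Dg(x)$ are then as follows.

- Block $(i,i)$ is multiplication by $a\mapsto r_{ia}$, followed by orthogonal projection onto $H_i$. Since $0\le r_{ia}\le\varepsilon+v$, its squared Frobenius norm is at most $(m-1)(\varepsilon+v)^2$.
- For $j\ne i$, block $(i,j)$ is the integral operator whose kernel is the Hoeffding component $(u_i)_{\{i,j\}}$. Its squared Frobenius norm is $\|(u_i)_{\{i,j\}}\|^2$.

The off-diagonal blocks in row $i$ thus contribute at most $\operatorname{Var}u_i(A)\le v(1-v)$. The whole block row contributes at most
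$$(m-1)\big[(\varepsilon+v)^2+v(1-v)\big]=(m-1)(\varepsilon^2+2\varepsilon v+v)\le(m-1)(1+\varepsilon)^2.$$
So $\|\varepsilon Dg(x)\|_F^2\le d(1+\varepsilon)^2$, and (2) gives the claim. ∎

Let $E$ be the set of $\varepsilon$-equilibria with positive entries. By Lemma 6, $g(E)$ contains the interior of $X$. By (1) and Lemma 7,
$$\operatorname{vol}X\le\int_E|\det Dg|\le(1+1/\varepsilon)^d\operatorname{vol}E.$$
This proves Theorem 1. ∎

**The sampling algorithm.** The gaps between $m-1$ sorted uniform numbers in $[0,1]$ form a uniform point of $\Delta$. Truncating these numbers to $O(\log(nm/\varepsilon))$ bits, for every player, changes each regret by at most $\varepsilon/2$. Sample such profiles and test them exactly. By Theorem 1 with $\varepsilon/2$, an $\varepsilon$-equilibrium appears within $(1+2/\varepsilon)^d$ trials in expectation.

**Short descriptions.** Round all payoffs down to multiples of $\varepsilon/4$. This leaves at most $(1+4/\varepsilon)^N$ games, and an $\varepsilon/2$-equilibrium of the rounded game is an $\varepsilon$-equilibrium of the original. By Theorem 1 and a union bound, a single list of $(1/\varepsilon)^{O(nm)}$ profiles contains an $\varepsilon$-equilibrium of every game. An index into this list takes $O(m\log(1/\varepsilon))$ bits per player, independently of $n$.

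## 4. Proof of Theorem 2

We replace $g$ by a low-degree approximation and sample points on its graph by solving polynomial equations. We use two standard results.

- **(A)** A subset of $\mathbb R^d$ defined by sign conditions on $s$ polynomials of degree at most $\delta$, with $\delta\ge2$, has $(s\delta)^{O(d)}$ connected components [BPR, Chapter 7].
- **(B)** Suppose we are given $\eta\in(0,1)$ and one integer polynomial in $d$ variables, with degree at most $\delta$ (where $\delta\ge2$) and $\ell$-bit coefficients. In time $\delta^{O(d)}\mathrm{poly}(\ell,\log(1/\eta))$ one can list rational points that come within $\eta$ of every isolated real zero in $[0,1]^d$ [Re; BPR, Chapter 12].

Use the coordinates $(x_{ia})_{a<m}$. Then $X\subseteq[0,1]^d$ and $\operatorname{vol}X=((m-1)!)^{-n}\ge m^{-d}$.

Put $\tau=\varepsilon/(4m)$. Let $G$ be the set of $\varepsilon$-equilibria in which all $nm$ probabilities are at least $\tau$. By Lemma 6, $g(G)$ contains every $y\in X$ whose entries are at least $1/(2m)$. These points form a copy of $X$ scaled by $1/2$, so
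$$\int_G|\det Dg|\ge(2m)^{-d}.\tag{6}$$

### Step 1: Taylor approximation from a constant grid

Let $T_zF$ be the Taylor polynomial of degree $\kappa\ge1$ of $F$ at $z$.

**Lemma 8.** Let $x\in G$, and let $F$ take values in $[0,1]$. Independently for each $j$, let $z_j$ be the empirical distribution of $16$ independent samples from $x_j$. Then the error $e=T_zF-F$ satisfies
$$\mathbb E_z\big[e(x)^2+\|\nabla e(x)\|^2\big]\le3m\,2^{-\kappa}/\tau.$$

*Proof.* Take the Hoeffding decomposition at $x$. The polynomial $w\mapsto F_S(x+w)$ is homogeneous of degree $s=|S|$. Therefore
$$F_S\big(z+t(x-z)\big)=(1-t)^sF_S(z).$$
Truncating at degree $\kappa$ in $t$ and setting $t=1$ shows that
$$e(x)=\sum_{|S|>\kappa}c_{|S|}F_S(z),\qquad|c_s|\le2^s.$$

Now $F_S(z)$ is an average of $16^{|S|}$ evaluations of $F_S$, each using one sample for every $j\in S$. Two evaluations, of the same or of different components, are orthogonal unless they use exactly the same samples. This is because some sample occurs in only one of them, and that evaluation has mean zero in this sample. Hence
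$$\mathbb E\,e(x)^2=\sum_{|S|>\kappa}c_{|S|}^2\,16^{-|S|}\|F_S\|^2\le\sum_{|S|>\kappa}4^{-|S|}\|F_S\|^2.\tag{7}$$
This holds for every real table and every degree $\kappa\ge0$.

The partial derivative of $F$ in the coordinate $x_{jb}$ is the expectation of the table $F'=F(b,\cdot)-F(m,\cdot)$, where the displayed argument is the action of $j$. The components of $F'$ are
$$F'_S=F_{S\cup\{j\}}(b,\cdot)-F_{S\cup\{j\}}(m,\cdot)\qquad(j\notin S),$$
and $\|F'_S\|^2\le(2/\tau)\|F_{S\cup\{j\}}\|^2$. The corresponding derivative of $T_zF$ is the Taylor polynomial of $F'$ of degree $\kappa-1$. Apply (7) to $F'$ and sum over $j,b$:
$$\mathbb E\|\nabla e(x)\|^2\le\frac{2m}{\tau}\sum_{|S|>\kappa}|S|\,4^{1-|S|}\|F_S\|^2\le\frac{2m}{\tau}\,2^{-\kappa}.$$
Together with (7), this proves the lemma. ∎

Define $g^z$ by replacing each $u_{ia}$ in (5) with $T_zu_{ia}$. It has degree at most $\kappa+2$, and it can be computed in polynomial time by expanding the multilinear payoffs around $z$.

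Write $e_{ib}=T_zu_{ib}-u_{ib}$. By the product rule, the value and gradient of $g^z_{ia}-g_{ia}$ on $X$ are bounded by $O(m/\varepsilon)\sum_b(|e_{ib}|+\|\nabla e_{ib}\|)$. By Lemma 8 we can therefore fix $\kappa=O(\log(m/\varepsilon))$ so that every $x\in G$ has a $16$-uniform profile $z$ with
$$\|g^z(x)-g(x)\|^2+\|Dg^z(x)-Dg(x)\|_F^2\le d.\tag{8}$$
Let $G_z$ be the set of $x\in G$ satisfying (8). There are at most $17^d$ choices of $z$. By (6), one of them satisfies
$$\int_{G_z}|\det Dg|\ge(34m)^{-d}.\tag{9}$$

### Step 2: a projection of the graph is large

Fix this $z$, and put $\Gamma(x)=(x,g^z(x))\in\mathbb R^{2d}$. For a set $J$ of $d$ of these $2d$ coordinates, let $\Gamma_J$ be the projection of $\Gamma$ onto them. We have
$$Dg=\big[\,Dg-Dg^z\ \big|\ I\,\big]\,D\Gamma.$$
On $G_z$, every $d\times d$ minor of the first factor has absolute value at most $2^{d/2}$, by (2) and (8). The Cauchy–Binet formula gives
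$$|\det Dg|\le2^{d/2}\sum_J|\det D\Gamma_J|.$$
There are at most $4^d$ sets $J$. By (9), one of them has $\int_{G_z}|\det D\Gamma_J|\ge(200m)^{-d}$.

Let $W=\Gamma_J(\{x\in G_z:\det D\Gamma_J(x)\ne0\})$. By Bézout's theorem, each system $\Gamma_J(x)=w$ has at most $(\kappa+2)^d$ nonsingular solutions. So (1) gives
$$\operatorname{vol}W\ge\big(200m(\kappa+2)\big)^{-d}.$$

On $G_z$, both $x$ and $g(x)$ lie in $[0,1]^d$. By (8), $W$ lies in the ball of radius $3\sqrt d$ about the origin. The unit lattice cubes meeting this ball lie in the ball of radius $4\sqrt d$, whose volume is at most $17^d$. Hence one of these cubes, $Q$, satisfies
$$\operatorname{vol}(W\cap Q)\ge p:=\big(3400m(\kappa+2)\big)^{-d}.$$

### Step 3: the algorithm

We first check that finite precision suffices. The intersection of $W$ with an axis-parallel line is a continuous image of a set defined by $O(d)$ polynomials of degree $O(d\kappa)$. By (A), it is a union of at most $K=(d\kappa)^{O(d)}$ intervals.

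Consequently, replacing one uniform coordinate by a uniform multiple of $2^{-b}$ changes the probability of $W$ by at most $K2^{-b}$. Replace the $d$ coordinates one at a time. For some $b=O(d\log(dm\kappa))$, a random point of this fine grid in $Q$ lies in $W$ with probability at least $p/2$.

One round of the algorithm does the following for each of the $2^{O(d)}$ triples $(z,J,Q)$.

1. Draw $w$ from the fine grid in $Q$.
2. Apply (B) to the single polynomial $\|\Gamma_J(x)-w\|^2$, with denominators cleared and $\eta=\tau/(2d)$.
3. Output any listed point that lies in $X$ and is a $2\varepsilon$-equilibrium.

For the triple found above, $w\in W$ with probability at least $p/2$. In that event the system $\Gamma_J(x)=w$ has a nonsingular, hence isolated, solution in $G$. Every point within $\eta$ of this solution passes step 3.

A round takes time $(\kappa+2)^{O(d)}\mathrm{poly}(B)$, and the expected number of rounds is at most $2/p$. This proves Theorem 2. ∎

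## 5. Proof of Theorem 3

We use the following concentration inequality of [BBP], in the form stated in [ArB]. Let $F$ take values in $[0,1]$, and let the $z_j$ be independent empirical distributions of $k$ samples from $x_j$. Then
$$\Pr\big[|F(z)-F(x)|>\eta\big]\le(4/\eta)\,e^{-\eta^2k/8}.$$

Set
$$\lambda=\frac{\ln(2m)}{\varepsilon},\qquad\eta=\frac1{8\lambda},\qquad k=\Big\lceil\frac8{\eta^2}\ln\frac{4m^2}{\eta}\Big\rceil,\qquad\sigma=nk\log m+5n.$$
Then $\sigma=O(n\varepsilon^{-2}\log^3m\,\log(m/\varepsilon))$, and the probability above is at most $m^{-2}$. By averaging, every $x\in X$ has a $k$-uniform profile $z$ such that all but at most $n/m$ players $i$ satisfy
$$\max_a|u_{ia}(z)-u_{ia}(x)|\le\eta.\tag{10}$$

### Random bonuses make equilibria sparse

Give player $i$ a bonus $y_{ia}$ for playing $a$. The bonuses are independent exponential variables of rate $\lambda$. For a fixed $z$, let $s_i(z)$ be the number of actions $a$ for which $u_{ia}(z)+y_{ia}$ is within $2\eta$ of its maximum over $a$.

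The exponential-shift argument of [MPVX] gives
$$\Pr[s_i(z)\ge t+1]\le(2\lambda\eta)^t=4^{-t}.$$
Here is the argument, for $1\le t<m$. Condition on which $t$ actions have the largest values, and on the values of all the other actions. Let $\theta$ be the largest of those other values. By memorylessness, the top $t$ values are independent, and each equals $\max(\theta,u_{ia}(z))$ plus an exponential variable of rate $\lambda$. The event requires all of them to be at most $\theta+2\eta$.

It follows that $\mathbb E\,2^{s_i(z)}\le4$. The players' bonuses are independent, so Markov's inequality gives
$$\Pr\Big[\sum_is_i(z)>\sigma-n\Big]\le2^{3n-\sigma}=m^{-nk}4^{-n}.$$
There are at most $m^{nk}$ choices of $z$. Also, all bonuses are at most $\varepsilon$ with probability at least $(1-me^{-\lambda\varepsilon})^n=2^{-n}$. So, with probability at least $2^{-n-1}$, all bonuses are at most $\varepsilon$ and $\sum_is_i(z)\le\sigma-n$ for every $k$-uniform $z$.

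On this event, let $x$ be an exact equilibrium of the game with bonuses. It is $\varepsilon$-well-supported in the original game. Choose $z$ as in (10). A player satisfying (10) uses at most $s_i(z)$ actions, and the other players use at most $n$ actions in total. The total support of $x$ is therefore at most $\sigma$. This proves the existence claim.

### Finding a sparse equilibrium

At most $(2m)^\sigma$ support profiles $S=(S_1,\dots,S_n)$ have total size at most $\sigma$. Let $\mathcal E_S$ be the event that all bonuses are at most $\varepsilon$ and the game with bonuses has an equilibrium with support $S$. For one such $S$,
$$\Pr[\mathcal E_S]\ge2^{-n-1}(2m)^{-\sigma}.$$

Parametrize the profiles supported within $S$ by $t\in[0,1]^q$, where $q=\sum_i(|S_i|-1)$. To do so, write each unit vector $\sqrt{x_i}$ in spherical coordinates,
$$(\cos\theta_1,\ \sin\theta_1\cos\theta_2,\ \dots,\ \sin\theta_1\cdots\sin\theta_{|S_i|-1}),\qquad\theta_\ell=\pi t_{i\ell}/2.$$
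The partial derivatives of $t\mapsto\sqrt{x(t)}$ are orthogonal and have length at most $\pi/2$. By (4), each function $u_{ia}(x(t))$ is $\pi/2$-Lipschitz.

Let $E$ be the set of $t$ at which every action in every $S_i$ is an $\varepsilon$-best response. Fix $a_i\in S_i$, and define
$$h(t)=\big(u_{ia_i}(x(t))-u_{ia}(x(t))\big)_{i,\ a\in S_i\setminus\{a_i\}}.$$
Each coordinate of $h$ is $\pi$-Lipschitz.

On $\mathcal E_S$, the players are indifferent among the actions they use, so the vector $(y_{ia}-y_{ia_i})$ lies in $h(E)$. Conditionally on the $y_{ia_i}$, this vector has density at most $\lambda^q$. By (3), $\Pr[\mathcal E_S]\le(\pi\lambda)^q\operatorname{vol}E$. Hence
$$\operatorname{vol}E\ge2^{-n-1}(2\pi m\lambda)^{-\sigma}.$$
When $q=0$, this simply says that $E$ is nonempty.

The algorithm cycles through all support profiles of total size at most $\sigma$. For each one, it samples $t$ and computes a rational profile within that support that approximates $x(t)$ to $O(\log(nm/\varepsilon))$ bits. It stops when this profile is $2\varepsilon$-well-supported. The expected time is $(m\lambda)^{O(\sigma)}\mathrm{poly}(B)=N^{O(\Lambda)}\mathrm{poly}(B)$. ∎

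## 6. Limited perception: proof of Theorem 4

### The model

We restate the multiplayer equilibrium of [JR, Appendix B]. Player $j$ has a set $T^j$ of possible perceptions, which we call *types*. Player $i$ considers a nonempty subset $T_i^j\subseteq T^j$ possible.

A type $t$ determines a nonempty set $U_t$ of compatible true payoff tables, normalized to $[0,1]$. Its worst-case payoff is
$$\varphi_t(x)=\inf_{u\in U_t}u(x).$$
This function is concave in each player's strategy separately, and it satisfies (4). The oracle evaluates it to any requested precision.

A response profile $R$ assigns a mixed strategy to every type. If type $t$ of player $i$ plays $p$, its value is
$$V_t(p;R)=\inf_{t_j\in T_i^j\ (j\ne i)}\varphi_t\big(p,(R(t_j))_{j\ne i}\big).$$
We call $R$ an $\varepsilon$-equilibrium if $V_t(R(t);R)\ge\sup_pV_t(p;R)-\varepsilon$ for every type $t$. Robust games are the case of one type per player.

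In [JR], the sets $T_i^j$ for a fixed $j$ are nested and depend only on the capability level of $i$. The set $T^j$ is the one for the lowest level. With a single level, each player has one type.

**Remark.** We do not use the exact existence theorem stated in [JR], because it fails for infinite type sets. Take two players, and let $x$ and $y$ be the probabilities of their first actions. Player 1 has payoff $x(1-2y)$. For $k\ge2$, put $v_k=y(x-\frac12-\frac1k)$. Let capability $1$ perceive every $v_k$ as $v_2$, and let all other perceptions be exact. This satisfies their axioms.

Give the players capabilities $1$ and $2$, and let player 2's true payoff be $v_2$. His types are then all the $v_k$. If $x\le1/2$, every type plays $y=0$, which forces $x=1$. If $x>1/2$, some type plays $y=1$, which forces $x=0$. So no exact equilibrium exists.

### The algorithm

Assume the type sets are finite, with $T$ types in total. Partition each $T^j$ into *classes* so that every $T_i^j$ is a union of classes. Let $Q$ be the total number of classes. Robust games have $Q=n$, and $L$ capability levels allow $Q\le nL$. Theorem 4 therefore follows from the next statement.

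**Proposition 9.** If every class is a singleton, or if $m=2$, then an $\varepsilon$-equilibrium can be found in expected time $(m/\varepsilon)^{O(mQ)}\mathrm{poly}(T)$.

We need a general form of the volume argument.

**Lemma 10.** Suppose each coordinate of $\Psi:[0,1]^q\to[0,1]^q$ is $K$-Lipschitz, and let $0<\delta<1$. Then
$$\operatorname{vol}\{w:\|\Psi(w)-w\|_\infty\le\delta\}\ge\big(\delta/(1+K)\big)^q.$$

*Proof.* For each $y\in[0,\delta]^q$, Brouwer's theorem gives a point $w$ with $w=y+(1-\delta)\Psi(w)$. Then $w-\Psi(w)=y-\delta\Psi(w)\in[-\delta,\delta]^q$. So the image of the set in question under $w\mapsto w-(1-\delta)\Psi(w)$ contains $[0,\delta]^q$. Apply (3). ∎

*Proof of Proposition 9.* Put $\tau=\varepsilon/(8m)$ and $\Delta_\tau=\{p\in\Delta:p_a\ge\tau\text{ for all }a\}$. Choose a set $P\subseteq\Delta_\tau$ of size $(m/\varepsilon)^{O(m)}$ that comes within total variation distance $\varepsilon/4$ of every point of $\Delta$.

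**Parameters.** Give each singleton class one *slot*, and each larger class two slots. A point $w\in[0,1]^q$, with $q\le2mQ$, assigns a vector $w_s\in[0,1]^m$ to each slot $s$. Let $p_s$ be the Euclidean projection of $w_s$ onto $\Delta_\tau$.

For a type $t$ of player $i$, define
$$\widehat V_t(p;w)=\min\varphi_t\big(p,(p_{s_j})_{j\ne i}\big),$$
where $s_j$ ranges over the slots of the classes contained in $T_i^j$. This function is concave in $p$, and $1$-Lipschitz in $p$ for total variation distance. By (4), it is $\tau^{-1/2}$-Lipschitz in $w$.

**Smoothed responses.** Put $\beta=4\ln|P|/\varepsilon$. Let $b_t(w)$ be the mean of the distribution on $P$ proportional to $\exp(\beta\widehat V_t(p;w))$. The expectation of $\widehat V_t$ under this distribution is at least $\max_P\widehat V_t-\ln|P|/\beta$. By concavity,
$$\widehat V_t(b_t(w);w)\ge\max_{p\in\Delta}\widehat V_t(p;w)-\varepsilon/2.\tag{11}$$
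The derivative of such a mean is a covariance with the derivative of the exponent. So each coordinate of $b_t$ is $K$-Lipschitz, with $K=\beta\tau^{-1/2}=\mathrm{poly}(m/\varepsilon)$.

**The fixed-point map.** In the slot of a singleton class $\{t\}$, let $\Psi(w)$ equal $b_t(w)$. For a larger class we have $m=2$, so strategies are ordered by their first coordinate. In its two slots, let $\Psi(w)$ equal the smallest and the largest $b_t(w)$ in the class. Each coordinate of $\Psi$ is $K$-Lipschitz.

By Lemma 10 with $\delta=\varepsilon/m$, a uniform $w$ satisfies $\|\Psi(w)-w\|_\infty\le\delta$ with probability $(\varepsilon/m)^{O(mQ)}$. For such a $w$, each $p_s$ is within total variation distance $\varepsilon/2$ of $\Psi(w)_s$, since $\Psi(w)_s\in\Delta_\tau$.

**Decoding.** The type in a singleton class plays $p_s$. For a larger class, let $I$ be the interval between its two slot strategies. Choose two distinct types attaining the smallest and the largest $b_t(w)$, and give them the lower and upper endpoints of $I$, respectively. Give every other type the point of $I$ nearest to $b_t(w)$. The resulting profile $R$ has every $R(t)$ within $\varepsilon/2$ of $b_t(w)$.

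Each class uses all its slot strategies and uses nothing outside their convex hull. Since $\varphi_t$ is separately concave,
$$V_t(\,\cdot\,;R)=\widehat V_t(\,\cdot\,;w).$$
This identity is exact, so no error accumulates over the players. By (11), $R$ is an $\varepsilon$-equilibrium.

**Cost.** Evaluating $\widehat V_t$ takes at most $4^Q$ oracle calls. Truncate $w$ to $O(\log(qK/\delta))$ bits, compute the projections exactly, and compute each $b_t$ to within $\varepsilon$. The identity above remains exact, and the regrets remain $O(\varepsilon)$. We certify a candidate by checking deviations to $P$, and we repeat until one passes. ∎

## 7. Proof of Theorem 5

The actions are now $0$ and $1$, and $x_j$ is the probability that player $j$ plays $1$.

### Lower bound

We use players who observe subset sums, as in [ArB, Proposition 1]. Their actions let us reconstruct mixed strategies by the argument of Dinur and Nissim [DN]. The game then rewards each observed player for contradicting the reconstruction.

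Put $\gamma=(1-2\varepsilon)/5$ and fix $k$. Let $\mathcal F$ be the set of fractions in $[0,1]$ with denominator at most $k$. Choose $r=O_\varepsilon(k^2)$ so that $h=\sqrt{r/\gamma}$ satisfies
$$2k(4h+2)\le\gamma r.$$

**The game.** There are $r$ *base players*. A *test* is a pair $(S,\ell)$ with $S\subseteq[r]$ and $\ell\in\{0,\dots,r\}$. Each test has $M$ *testers*, where $M=O_\varepsilon(r)$ is odd. A tester earns $1$ if his action equals the indicator of $\sum_{j\in S}a_j\ge\ell$, and $0$ otherwise. The *answer* to a test is the majority action of its testers.

For $\xi\in\mathcal F^r$, write $\xi(S)=\sum_{j\in S}\xi_j$. Call $\xi$ *consistent* if every test with $\xi(S)\ge\ell+h$ has answer $1$ and every test with $\xi(S)\le\ell-h$ has answer $0$. Let $\hat x$ be the lexicographically first consistent vector, or $0$ if there is none. It depends only on the testers' realized actions.

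Base player $j$ earns $1$ if his action equals the indicator of $\hat x_j<1/2$, and $0$ otherwise.

**Consistent vectors are close.** Two consistent vectors satisfy $|\xi(S)-\xi'(S)|<2h+1$ for every $S$. Otherwise some integer $\ell$ between the two sums would require both answers. Hence $\|\xi-\xi'\|_1\le4h+2$.

An element of $\mathcal F$ below $1/2$ is at most $1/2-1/(2k)$. So the indicators of $\xi_j<1/2$ and $\xi'_j<1/2$ differ for at most $2k(4h+2)\le\gamma r$ indices $j$.

**No equilibrium lies on the grid.** Suppose that, in an $\varepsilon$-equilibrium, the base players use $x\in\mathcal F^r$. Consider a test with $|x(S)-\ell|\ge h$. By Chebyshev's inequality, the answer required by $x$ wins with probability at least $1-\gamma/4$. Each of its testers therefore plays the other action with probability at most
$$\varepsilon/(1-\gamma/2)<1/2.$$
The testers randomize independently, and there are $(r+1)2^r$ tests. By Hoeffding's inequality and a union bound, a suitable $M=O_\varepsilon(r)$ makes $x$ consistent with probability at least $1-\gamma$.

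Averaging over $j$ gives a base player for whom the indicators of $\hat x_j<1/2$ and $x_j<1/2$ differ with probability at most $2\gamma$. For this player, the action $\mathbf 1[x_j<1/2]$ beats the other action by at least $1-4\gamma$. Yet he plays it with probability at most $1/2$. His regret is at least $(1-4\gamma)/2>\varepsilon$, a contradiction.

The game has $2^{O_\varepsilon(k^2)}$ players. Adding dummy players proves part 1.

### Upper bound

Let $f_i=u_{i1}-u_{i0}$. The regret of player $i$ is $\max\{(1-x_i)f_i(x),\,-x_if_i(x)\}$. Take an exact equilibrium $x$ of the game with strategies restricted to $[\varepsilon/4,1-\varepsilon/4]$. Its regrets in the original game are at most $\varepsilon/4$.

The Hoeffding decomposition gives
$$f_i(x+\xi)-f_i(x)=\sum_{S\ne\emptyset}c_S\prod_{j\in S}\frac{\xi_j}{\sqrt{x_j(1-x_j)}},\qquad\sum_Sc_S^2\le1.$$

Round each $x_j$ independently and without bias to an adjacent multiple of $1/k$, obtaining $z=x+\xi$. Put $q=2+\ln n$ and $\rho^2=8/(\varepsilon k^2)$. The function $|f_i(x+\xi)-f_i(x)|^q$ is convex in each $\xi_j$. Its expectation therefore does not decrease if we replace the $\xi_j$ by independent uniform values $\pm1/k$.

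Bonami's hypercontractive inequality [O, Chapter 9] states that, for independent uniform signs $\chi_j$ and $q\ge2$,
$$\Big\|\sum_S\alpha_S\prod_{j\in S}\chi_j\Big\|_q^2\le\sum_S(q-1)^{|S|}\alpha_S^2.$$
Since $x_j(1-x_j)\ge\varepsilon/8$, it gives $\|f_i(z)-f_i(x)\|_q^2\le q\rho^2$ whenever $q\rho^2\le1$.

For $k\ge16\,\varepsilon^{-3/2}\sqrt q$ we have $\sqrt q\,\rho\le\varepsilon/(2e)$. By Markov's inequality,
$$\Pr\big[|f_i(z)-f_i(x)|>\varepsilon/2\big]\le e^{-q}<1/n.$$
So some $k$-uniform $z$ has $|f_i(z)-f_i(x)|\le\varepsilon/2$ for all $i$. Its regrets are at most $\varepsilon/4+\varepsilon/2+1/k\le\varepsilon$. This proves part 2. ∎

## 8. What remains open

Our algorithms are randomized. A deterministic polynomial-time scheme remains open, and Theorem 5 rules out obtaining one by enumerating a uniform grid. We do not know whether the exponent in Theorem 3 can be reduced to $O(\varepsilon^{-2}\log m)$. When classes contain many perceptions, our limited-perception algorithm covers only two actions per player.
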